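\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\numberwithin{equation}{section}

\begin{document}

\title[Nuclear $C^*$-Algebras and Cuntz Operator Systems]{Nuclear $C^*$-Algebras as Unions of Operator Systems Generated by Cuntz Isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cl S_n$ be the operator system generated by $n$ Cuntz isometries. We prove that a separable unital $C^*$-algebra is the closure of an increasing sequence of finite direct sums of operator systems $M_k(\cl S_n)$, $n\geq 2$, if and only if it is nuclear and has no nonzero type I ideal. In particular, a simple separable unital $C^*$-algebra is nuclear if and only if it is the closure of an increasing sequence of finite dimensional $C^*$-nuclear operator subsystems. Neither quasidiagonality nor the Universal Coefficient Theorem is assumed. We also embed every separable unital exact $C^*$-algebra with a faithful amenable trace into $\cl Q_\omega\otimes\cl O_2$, with range inside $\cl Q_\omega\otimes\cl S_2$. As a consequence, the number of isometries needed to approximate a simple nuclear $C^*$-algebra locally detects both quasidiagonality and stable finiteness.
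\end{abstract}
\maketitle

\section{Introduction}

For $2\leq n<\infty$, let $S_1,\dots,S_n$ generate the Cuntz algebra $\cl O_n$, and put $\cl S_n=\Span\{1,S_i,S_i^*:1\leq i\leq n\}$. We also write $\cl S_1=\Span\{1,z,\bar z\}\subseteq\cl O_1=C(\bb T)$. Paulsen and Zheng \cite{PZ16} showed directly that $\cl S_n$ is $C^*$-nuclear, and from this they obtained a new proof that $\cl O_n$ is nuclear. Thus the nuclearity of $\cl O_n$ can be seen on a finite dimensional subspace. In this paper we show that the same operator systems explain the nuclearity of \emph{every} separable unital simple nuclear $C^*$-algebra.

An injective von Neumann algebra with separable predual is generated by an increasing sequence of finite dimensional subalgebras. The usual counterpart for nuclear $C^*$-algebras is the completely positive approximation property, which has been extended to operator systems \cite{HP11} and expressed through inductive systems \cite{CW23,CGLS25}. In these descriptions, however, the matrix algebras need not embed into the algebra. Blackadar and Kirchberg \cite{BK97,BK01} determined when they do: a separable $C^*$-algebra is the closure of an increasing sequence of completely order isomorphic copies of finite dimensional $C^*$-algebras if and only if it is nuclear and inner quasidiagonal. This excludes all infinite algebras. Junge, Ozawa and Ruan \cite{JOR03} covered all nuclear $C^*$-algebras by allowing a completely bounded distortion of at most $6$, and they showed that for infinite algebras the distortion cannot be close to $1$.

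We keep the embeddings exact and change the building blocks. Our main result, Theorem \ref{main}, says that \emph{a separable unital $C^*$-algebra is the closure of an increasing sequence of completely order isomorphic copies of finite direct sums of the systems $M_k(\cl S_n)$, $n\geq2$, if and only if it is nuclear and has no nonzero type I ideal}. A single summand suffices exactly when the algebra is also prime. So for simple algebras, nuclearity is equivalent to a form of hyperfiniteness in which matrix algebras are replaced by finite dimensional $C^*$-nuclear operator systems. Such systems are not classified, although those coming from graphs now are \cite{DR26}. Our theorem shows that for this purpose the examples of Paulsen and Zheng are enough.

It is then natural to ask how many isometries are needed. For local approximation of an infinite dimensional simple nuclear algebra, we find that one is enough exactly when the algebra is quasidiagonal, that two are enough exactly when it is stably finite, and that otherwise no bounded number is enough. The middle statement comes from an embedding theorem. Let $\cl Q_\omega$ be the norm ultrapower of the universal UHF algebra $\cl Q$. By \cite{TWW17,GAB17}, a separable exact $C^*$-algebra with a faithful amenable trace embeds into $\cl Q_\omega$, provided that it satisfies the Universal Coefficient Theorem (UCT). We show that the UCT can be dropped if $\cl Q_\omega$ is replaced by $\cl Q_\omega\otimes\cl S_2$.

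In section 2, we find the properties that an algebra must have if it is approximated by Cuntz operator systems.

In section 3, we show how to turn an almost multiplicative factorization of the identity into a complete order embedding. The idea of perturbing a map on an almost central corner is taken from \cite{BK01}. Here the corner is a copy of $\cl O_2$ in the bidual, obtained by combining excision \cite{AAP86} with a theorem of Blackadar, in the spirit of \cite{KIR95}.

In section 4, we prove the main theorem.

In section 5, we prove the embedding theorem. As in \cite{TWW17}, we start from a representation of the cone with Lebesgue trace. Instead of joining two such cones, which is where the UCT is needed, we identify one cone with a rescaled copy of itself.

In section 6, we determine the number of isometries.

We refer to \cite{KPTT11} for tensor products of operator systems, and to \cite{BO08,PED79} for standard facts about $C^*$-algebras. We close this section with our terminology and the deeper results that we quote. Operator subsystems contain the unit, complete order embeddings are unital, and u.c.p.\ stands for unital completely positive. An operator system $\cl P$ is \textbf{$C^*$-nuclear} if $\cl P\otimes_{\min}\cl B=\cl P\otimes_{\max}\cl B$ for all unital $C^*$-algebras $\cl B$. A $C^*$-algebra is \textbf{antiliminal} if it has no nonzero type I ideal or, equivalently, no nonzero commutative hereditary subalgebra. Every infinite dimensional simple unital $C^*$-algebra is antiliminal.

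\begin{defn}
A \textbf{Cuntz block} is an operator system $M_k(\cl S_n)$ with $k\geq1$ and $n\geq2$. A \textbf{Cuntz system} is a finite direct sum of Cuntz blocks.
\end{defn}

\begin{defn}
A unital $C^*$-algebra $\cl A$ is \textbf{locally approximated} by a class of operator systems if, for each finite $F\subseteq\cl A$ and $\epsilon>0$, there is a subsystem $\cl P\subseteq\cl A$, completely order isomorphic to a member of the class, with $\operatorname{dist}(x,\cl P)<\epsilon$ for all $x\in F$.
\end{defn}

\begin{thm}\cite{PZ16}\label{PZ}
The operator systems $\cl S_n$, $n\geq 2$, are $C^*$-nuclear.
\end{thm}

The $C^*$-envelope of $\bigoplus_iM_{k_i}(\cl S_{n_i})$ is $\bigoplus_iM_{k_i}(\cl O_{n_i})$, since no summand can be omitted and the summands are simple. That of $M_k(\cl S_1)$ is $M_k(C(\bb T))$, and a unital $C^*$-algebra is its own envelope.

\begin{prop}\cite{HAM79}\label{envelope}
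If $\Psi:\cl P\to\cl A$ is a complete order embedding into a $C^*$-algebra, then $\Psi^{-1}$ extends to a $*$-homomorphism of $C^*(\Psi(\cl P))$ onto the $C^*$-envelope of $\cl P$.
\end{prop}

\begin{thm}\cite{KP00}\label{KP}
Every separable unital exact $C^*$-algebra embeds unitally into $\cl O_2$. Every u.c.p.\ map $\cl O_2\to\cl O_2$ is a point-norm limit of maps $x\mapsto s^*xs$, where $s\in\cl O_2$ is a nonunitary isometry.
\end{thm}

\begin{thm}\cite{BLA85}\label{subquotient}
A $C^*$-algebra which is not of type I has a $C^*$-subalgebra with quotient $\cl O_2$.
\end{thm}

\begin{thm}\cite[Theorem D]{SCH20}\label{Sch}
Let $\cl B$ be a separable unital exact $C^*$-algebra which satisfies the UCT, and let $\tau$ be a faithful amenable trace on $\cl B$. Every unital, trace-preserving homomorphism $K_0(\cl B)\to K_0(\cl Q)$ is induced by a unital, trace-preserving embedding $\cl B\to\cl Q$, which is unique up to approximate unitary equivalence.
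\end{thm}

\section{$C^*$-Algebras Approximated by Cuntz Systems}

We first deal with the necessity of the conditions in the main theorem.

\begin{prop}\label{nuclear}
Cuntz systems are $C^*$-nuclear. A unital $C^*$-algebra which is locally approximated by $C^*$-nuclear operator systems is nuclear.
\end{prop}
\begin{proof}
For both the min and the max tensor product we have $M_k(\cl S_n)\otimes\cl B=\cl S_n\otimes M_k(\cl B)$. So blocks are $C^*$-nuclear by Theorem \ref{PZ}. The property passes to finite direct sums, because the inclusions of the summands and the projections onto them are completely positive.

Let $\cl A$ be as in the second statement, and let $x$ be a self-adjoint element of the algebraic tensor product $\cl A\odot\cl B$. Given $\epsilon>0$, there are a $C^*$-nuclear $\cl P\subseteq\cl A$ and a self-adjoint $y\in\cl P\odot\cl B$ with $\|x-y\|_{\max}<\epsilon$. The elements $\|y\|_{\min}1\pm y$ are positive in $\cl P\otimes_{\min}\cl B=\cl P\otimes_{\max}\cl B$, and hence in $\cl A\otimes_{\max}\cl B$. Thus $\|x\|_{\max}\leq\|x\|_{\min}+2\epsilon$. By the $C^*$-identity, the two norms agree on all of $\cl A\odot\cl B$.
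\end{proof}

\begin{prop}\label{necessary}
If $\cl A$ is locally approximated by Cuntz systems, then it is antiliminal. If it is locally approximated by Cuntz blocks, then it is also prime.
\end{prop}
\begin{proof}
Let $b\in\cl A$ be positive with $\|b\|=1$. Choose a Cuntz system $\cl P\subseteq\cl A$ and a self-adjoint $y\in\cl P$ with $\|y-b\|<1/3$, and put $d=(y-1/3)_+$. Let $\sigma:C^*(\cl P)\to\cl C$ be the homomorphism onto the envelope. It is an order isomorphism on $\cl P$, so $\sigma(d)\neq0$.

Suppose that $b\cl Ab$ is commutative. Then $\pi(b)$ has rank at most one for every irreducible representation $\pi$ of $\cl A$. The same holds for $\pi(d)$, since otherwise a unit vector $\xi\in\ker\pi(b)$ would satisfy $\langle\pi(y)\xi,\xi\rangle\geq1/3$. Hence $d\cl Ad$ is commutative, and so is $\sigma(d)\cl C\sigma(d)$. This is impossible, as $\cl C$ is antiliminal.

Suppose now that $I_1,I_2$ are nonzero ideals with $I_1I_2=0$, and carry out the construction for elements $b_i\in I_i$, with one block $\cl P$. Then $d_i\in I_i$, because $y_i$ has norm less than $1/3$ modulo $I_i$. So $\sigma(d_1)\cl C\sigma(d_2)=0$, which contradicts the simplicity of $\cl C$.
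\end{proof}

\section{From Approximate Factorizations to Complete Order Embeddings}

The goal of this section is Theorem \ref{realize}. We begin with two standard approximation arguments.

\begin{lemma}\label{return}
Let $\cl A$ be unital and nuclear, let $F\subseteq\cl A$ be a finite set of unitaries, and let $\delta>0$. There are a finite dimensional subsystem $\cl E\subseteq\cl A$, an integer $N$ and $\eta>0$ with the following property. If $\theta:\cl A\to\cl C$ is a u.c.p.\ map into a $C^*$-algebra and
\begin{equation}\label{norming}
\|\theta^{(N)}(x)\|\geq(1-\eta)\|x\|\quad\text{for all }x\in M_N(\cl E),
\end{equation}
then there is a u.c.p.\ map $\psi:\cl C\to\cl A$ with $\|\psi\theta(u)-u\|<\delta$ for $u\in F$.
\end{lemma}
\begin{proof}
Choose u.c.p.\ maps $\phi_0:\cl A\to M_N$ and $\psi_0:M_N\to\cl A$ with $\|\psi_0\phi_0(u)-u\|<\delta/2$ on $F$, and let $\cl E=\Span(\{1\}\cup F\cup F^*)$. By \eqref{norming} and Smith's lemma, the unital self-adjoint map $\phi_0\circ(\theta|_{\cl E})^{-1}$ has completely bounded norm at most $(1-\eta)^{-1}$. It is therefore within $2\eta/(1-\eta)$ of a u.c.p.\ map \cite[Appendix B]{BO08}, which extends to $\phi:\cl C\to M_N$ by Arveson's theorem. For small $\eta$, the map $\psi=\psi_0\phi$ works.
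\end{proof}

If $\pi$ is a representation of $\cl A$ and $\xi_1,\dots,\xi_N$ are orthonormal vectors, we call $\phi(x)=[\langle\pi(x)\xi_l,\xi_k\rangle]_{k,l}\in M_N$ a \emph{finite compression} of $\pi$.

\begin{lemma}\label{compress}
Let $\pi:\cl A\to B(\cl H)$ be a unital representation, and let $\theta:\cl A\to\cl O_2$ be a u.c.p.\ map vanishing on $\ker\pi$. Then $\theta$ is a point-norm limit of maps $x\mapsto V^*(\phi(x)\otimes1)V$, where $\phi:\cl A\to M_N$ is a finite compression of $\pi$ and $V\in M_{N,1}(\cl O_2)$ is an isometry.
\end{lemma}
\begin{proof}
Since $\cl O_2$ is nuclear, we may assume that $\theta=\psi_0\phi_0\pi$, with u.c.p.\ maps $\phi_0:B(\cl H)\to M_m$ and $\psi_0:M_m\to\cl O_2$. After a further approximation, $\phi_0$ is normal. Fix a unit vector $\xi$. As $P$ increases through the finite rank projections fixing $\xi$, we have $PTP+\langle T\xi,\xi\rangle(1-P)\to T$ ultraweakly. So we may assume that $\theta=\gamma\phi$, with $\phi$ a finite compression and $\gamma:M_N\to\cl O_2$ u.c.p.

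Write $[\gamma(E_{kl})]=T^*T$ with $T\in M_N(\cl O_2)$. Choose isometries $t_1,\dots,t_N\in\cl O_2$ with orthogonal ranges, and put $v_l=\sum_mt_mT_{ml}$. Then $v_k^*v_l=\gamma(E_{kl})$, so the column $V$ with entries $v_l$ satisfies $\gamma(y)=V^*(y\otimes1)V$.
\end{proof}

Let $\cl D\subseteq\cl A$ be a $C^*$-subalgebra and $\sigma:\cl D\to\cl B$ a surjective $*$-homomorphism. We write $z_\sigma\in\cl D^{**}\subseteq\cl A^{**}$ for the central projection of $\cl D^{**}$ complementary to the support of $\ker\sigma$. The formula $j_\sigma(\sigma(d))=z_\sigma d$ defines an injective $*$-homomorphism $j_\sigma:\cl B\to z_\sigma\cl A^{**}z_\sigma$.

\begin{lemma}\label{corner}
Let $\cl A$ be unital and antiliminal. Let $\phi_i:\cl A\to M_{N_i}$, $1\leq i\leq r$, be finite compressions of pairwise inequivalent irreducible representations $\pi_i$. Given a finite set $F$ of contractions and $\delta>0$, there are a $C^*$-subalgebra $\cl D\subseteq\cl A$ and a surjective $*$-homomorphism $\sigma:\cl D\to\bigoplus_iM_{N_i}(\cl O_2)$ such that
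\[ \bigl\|z_\sigma xz_\sigma-j_\sigma\bigl((\phi_i(x)\otimes1)_i\bigr)\bigr\|<\delta,\qquad x\in F. \]
\end{lemma}
\begin{proof}
Let $\cl K_i$ be the subspace defining $\phi_i$, and let $\xi_i$ be its first basis vector. Let $\cl A_0$ consist of those $x\in\cl A$ for which each $\cl K_i$ reduces $\pi_i(x)$. By Kadison's transitivity theorem, $\phi=\bigoplus\phi_i$ restricts to a $*$-homomorphism of $\cl A_0$ onto $\cl M=\bigoplus M_{N_i}$. The cone over $\cl M$ is projective \cite{LOR97}, so there is a $*$-homomorphism $\chi:C_0((0,1])\otimes\cl M\to\cl A_0$ with $\phi\chi(f\otimes y)=f(1)y$. Fix positive contractions $f,g\in C_0((0,1])$ with $g(1)=1$ and $fg=g$, and set
\[ c_{ik}=\chi(f\otimes E^i_{k1}),\qquad b_i=\chi(g\otimes E^i_{11}), \]
where the $E^i_{kl}$ are the matrix units of $\cl M$. Then $c_{ik}^*c_{jl}=0$ unless $(i,k)=(j,l)$, and $c_{ik}^*c_{ik}b_i=b_i$.

Consider the finitely many elements
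\[ y=c_{ik}^*\,x\,c_{jl}-\delta_{ij}\,\phi_i(x)_{kl}\,c_{i1}^*c_{i1},\qquad x\in F. \]
Each has norm at most $2$ and satisfies $\pi_m(y)\xi_m\perp\xi_m$ for all $m$. By transitivity there is $y'\in\cl A$ with $\pi_m(y')\xi_m=\pi_m(y)\xi_m$ and $\pi_m(y')^*\xi_m=0$ for all $m$. Hence $y\in L+L^*$, where $L=\{x:\pi_m(x)\xi_m=0\text{ for all }m\}$. Given $0<\eta<1$, take $a=1-e$ with $e$ far out in an approximate unit of $L\cap L^*$. Then $0\leq a\leq1$, $\pi_m(a)\xi_m=\xi_m$ for all $m$, and $\|aya\|<\eta$ for all our elements $y$.

The element $b_iab_i$ has norm one. Let $\cl B_i\neq0$ be the hereditary subalgebra generated by $(b_iab_i-(1-\eta))_+$, and let $s_i\in\cl A^{**}$ be its support. From $s_ib_iab_is_i\geq(1-\eta)s_i$ we get $\|(1-b_i)s_i\|\leq\sqrt\eta$ and $\|(1-a)b_is_i\|\leq\sqrt\eta$. Thus $\|(1-a)s_i\|\leq2\sqrt\eta$, and
\begin{equation}\label{excise} \|s_iys_j\|\leq\eta+8\sqrt\eta. \end{equation}

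As $\cl A$ is antiliminal, $\cl B_i$ is not of type I. Theorem \ref{subquotient} gives $\cl D_i\subseteq\cl B_i$ and a surjection $\sigma_i:\cl D_i\to\cl O_2$. Put $z_i=z_{\sigma_i}\leq s_i$. Since $c_{ik}^*c_{ik}$ is a unit for $\cl B_i$, the map $(d^i_{kl})\mapsto\sum c_{ik}d^i_{kl}c_{il}^*$ is an isomorphism of $\bigoplus M_{N_i}(\cl D_i)$ onto a subalgebra $\cl D\subseteq\cl A$. Let $\sigma$ be the surjection induced by the $\sigma_i$. Then
\[ z_\sigma=\sum_{i,k}c_{ik}z_ic_{ik}^*,\qquad j_\sigma\bigl((\phi_i(x)\otimes1)_i\bigr)=\sum_{i,k,l}\phi_i(x)_{kl}\,c_{ik}z_ic_{il}^*. \]
By \eqref{excise}, the norm in the statement is at most $(\sum N_i)^2(\eta+8\sqrt\eta)$. This is less than $\delta$ for small $\eta$.
\end{proof}

\begin{thm}\label{realize}
Let $\cl A$ be unital and antiliminal, and let $\cl C$ be a finite direct sum of separable unital nuclear $C^*$-algebras. Let $\theta:\cl A\to\cl C$ and $\psi:\cl C\to\cl A$ be u.c.p.\ maps, and suppose that each coordinate of $\theta$ vanishes on the kernel of some irreducible representation of $\cl A$. Let $F\subseteq\cl A$ be a finite set of unitaries and $0<\delta\leq1$, and assume that for $u\in F$,
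\[ \|\theta(u)^*\theta(u)-1\|<\delta,\qquad\|\theta(u)\theta(u)^*-1\|<\delta,\qquad\|\psi\theta(u)-u\|<\delta. \]
Then there is a complete order embedding $\Psi:\cl C\to\cl A$ with $\|\Psi\theta(u)-u\|<3\sqrt\delta$ for $u\in F$.
\end{thm}
\begin{proof}
Group together the summands whose irreducible representations are equivalent, and embed each group unitally into $\cl O_2$. Then $\cl C$ is a unital subalgebra of $\cl O_2^r=\cl O_2\oplus\dots\oplus\cl O_2$, and the $i$-th coordinate $\theta_i$ of $\theta$ vanishes on $\ker\pi_i$, where the $\pi_i$ are pairwise inequivalent.

By Lemma \ref{compress}, choose $\phi_i$ and $V_i$ with $\|V_i^*(\phi_i(u)\otimes1)V_i-\theta_i(u)\|<\delta/2$ on $F$. Apply Lemma \ref{corner} with $\delta/2$ to obtain $\cl D$ and $\sigma$. Write $V=(V_i)_i$, and define an injective $*$-homomorphism
\[ \iota:\cl C\to\cl A^{**},\qquad\iota(y)=j_\sigma(VyV^*). \]
The projection $q=\iota(1)$ lies under $z_\sigma$, and $\|quq-\iota\theta(u)\|<\delta$ for $u\in F$. Since $u$ is unitary,
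\[ \|(1-q)uq\|^2=\|q-(quq)^*(quq)\|\leq3\delta, \]
and in the same way $\|qu(1-q)\|^2\leq3\delta$. So the map $\Psi_\infty(y)=\iota(y)+(1-q)\psi(y)(1-q)$ satisfies
\begin{equation}\label{bidual} \|\Psi_\infty\theta(u)-u\|\leq\delta+\sqrt{3\delta}<3\sqrt\delta,\qquad u\in F. \end{equation}

It remains to move $\Psi_\infty$ from $\cl A^{**}$ into $\cl A$ without changing its corner at $q$. By the Choi--Effros lifting theorem, there is a completely positive contraction $\beta:\cl C\to\cl D$ with $\sigma\beta(y)=VyV^*$. For an increasing approximate unit $(e_\lambda)$ of $\ker\sigma$, put
\[ \beta_\lambda(y)=(1-e_\lambda)^{1/2}\beta(y)(1-e_\lambda)^{1/2},\qquad h_\lambda=(1-\beta_\lambda(1))^{1/2}, \]
\[ \Psi_\lambda(y)=\beta_\lambda(y)+h_\lambda\psi(y)h_\lambda. \]
Each $\Psi_\lambda:\cl C\to\cl A$ is u.c.p. We have $\beta_\lambda(y)z_\sigma=\iota(y)$, so $h_\lambda q=0$ and
\begin{equation}\label{left} q\Psi_\lambda(y)q=\iota(y),\qquad y\in\cl C. \end{equation}
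Moreover $\beta_\lambda(y)\to\iota(y)$ and $h_\lambda\to1-q$ strongly, so $\Psi_\lambda\to\Psi_\infty$ in the point-weak$^*$ topology.

By \eqref{bidual} and the Hahn--Banach theorem, applied in the $\ell^\infty$-sum of $|F|$ copies of $\cl A$, some convex combination $\Psi$ of the $\Psi_\lambda$ satisfies $\|\Psi\theta(u)-u\|<3\sqrt\delta$ for all $u\in F$. It is u.c.p.\ and still satisfies \eqref{left}. As $\iota$ is an injective $*$-homomorphism, $\Psi$ is a complete order embedding.
\end{proof}

\section{The Approximation Theorem}

Let $\cl L\subseteq\cl O_2$ be the dense $*$-algebra spanned by the elements $S_\mu S_\nu^*$, where $\mu,\nu$ are words in $\{1,2\}$. The first lemma trades the length of these words for the number of isometries. The embedding $\rho_0$ in its proof is of the periodic kind familiar from \cite{WZ10}.

\begin{lemma}\label{root}
For each finite dimensional subspace $\cl E\subseteq\cl L$ there is a unital embedding $\rho:\cl O_2\to M_k(\cl O_n)$, for some $k$ and some $n\geq2$, with $\rho(\cl E)\subseteq M_k(\cl S_n)$.
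\end{lemma}
\begin{proof}
Choose $m\geq1$ with $\cl E\subseteq\Span\{S_\mu S_\nu^*:|\mu|,|\nu|\leq m\}$, and put $n=2^m$. Index the generators $T_v$ of $\cl O_n$ by the words of length $m$, and the rows of $M_{n-1}$ by the words of length less than $m$. The elements
\[ \rho_0(S_i)=\sum_{|w|<m-1}E_{iw,w}\otimes1+\sum_{|w|=m-1}E_{\emptyset,w}\otimes T_{iw},\qquad i=1,2, \]
satisfy the Cuntz relations, so they define $\rho_0:\cl O_2\to M_{n-1}(\cl O_n)$. In a nonzero term of a product of at most $m$ of them, the second sum is used at most once. Hence the entries of $\rho_0(\cl E)$ lie in $\Span\{1,T_v,T_v^*,T_vT_w^*\}$. The isomorphism $x\mapsto[T_a^*xT_b]_{a,b}$ of $\cl O_n$ onto $M_n(\cl O_n)$ carries this span into $M_n(\cl S_n)$. Apply it to each entry of $\rho_0$.
\end{proof}

\begin{lemma}\label{polynomial}
Let $\cl P$ be a finite dimensional operator system. Every u.c.p.\ map $\gamma:\cl P\to\cl O_2$ is a norm limit of u.c.p.\ maps with range in $\cl L$.
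\end{lemma}
\begin{proof}
Take a self-adjoint basis $1,p_1,\dots,p_d$, and let $f_1,\dots,f_d$ be the coordinate functionals of $p_1,\dots,p_d$. Choose a faithful state $\varphi$ and $c>0$ with $c\varphi\pm f_i\geq0$. Given $\eta>0$, pick self-adjoint $b_i\in\cl O_2$ with $\|b_i\|\leq\eta$ and $\gamma(p_i)+b_i\in\cl L$. The map
\[ y\mapsto f_i(y)b_i+c\eta\varphi(y)1=\tfrac12(c\varphi+f_i)(y)(\eta+b_i)+\tfrac12(c\varphi-f_i)(y)(\eta-b_i) \]
is completely positive. Add these $d$ maps to $\gamma$ and divide by $1+dc\eta$.
\end{proof}

The next proposition is the inductive step.

\begin{prop}\label{step}
Let $\cl A$ be separable, unital, nuclear and antiliminal. Let $\cl P$ be a Cuntz system or $\bb C$, let $\cl C$ be its $C^*$-envelope, and let $\Psi:\cl C\to\cl A$ be a complete order embedding. Given a finite set $G\subseteq\cl A$ and $\epsilon>0$, there are a Cuntz system $\cl P'$ with envelope $\cl C'$ and complete order embeddings $\Psi':\cl C'\to\cl A$ and $\iota:\cl P\to\cl P'$ such that
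\[ \|\Psi'\iota-\Psi|_{\cl P}\|<\epsilon\qquad\text{and}\qquad\operatorname{dist}(x,\Psi'(\cl P'))<\epsilon\quad\text{for }x\in G. \]
If $\cl A$ is prime and $\cl P$ is a block or $\bb C$, then $\cl P'$ can be taken to be a block.
\end{prop}
\begin{proof}
Choose a finite set $F$ of unitaries and $0<\delta\leq1$ such that every linear map on $\cl A$ which moves the elements of $F$ by less than $3\sqrt\delta$ moves those of $G$, and those of the unit ball of $\Psi(\cl P)$, by less than $\epsilon/2$. Take $\cl E,N,\eta$ from Lemma \ref{return}.

Write $\cl C=\cl C_1\oplus\dots\oplus\cl C_r$ with simple summands, and $y=(y_1,\dots,y_r)$ for $y\in\cl C$. Fix an irreducible representation $\rho_j$ of $\cl C_j$. By Proposition \ref{envelope}, $\Psi(y)\mapsto\rho_j(y_j)$ extends to an irreducible representation of $C^*(\Psi(\cl C))$. This is a subrepresentation of the restriction of an irreducible representation $\pi_j$ of $\cl A$. Compressing, we obtain a u.c.p.\ map $\alpha_j$ on $\pi_j(\cl A)$ with
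\begin{equation}\label{alpha} \alpha_j\pi_j\Psi(y)=\rho_j(y_j),\qquad y\in\cl C. \end{equation}
By compactness, we can add irreducible representations $\pi_{r+1},\dots,\pi_{r'}$ so that $\bigoplus_{j\leq r'}\pi_j$ satisfies \eqref{norming}. If $\cl A$ is prime and $r=1$, we instead take $r'=1$ and let $\pi_1$ be a faithful irreducible representation. In that case Arveson's theorem provides $\alpha_1$. By Theorem \ref{KP}, there are unital $*$-homomorphisms $\theta_j:\cl A\to\cl O_2$ with $\ker\theta_j=\ker\pi_j$.

Fix $j\leq r$. For every $l\geq1$, the algebra $\cl L$ contains $l$ isometries whose range projections sum to $1$. Hence there is a unital embedding $\kappa_j:\cl C_j\to\cl O_2$ with $\kappa_j(y_j)\in\cl L$ for $y\in\cl P$. It factors approximately through matrix algebras. By \eqref{alpha} and Arveson's theorem, the map $y\mapsto\kappa_j(y_j)$ is thus a point-norm limit of maps $\lambda\theta_j\Psi$ with $\lambda:\cl O_2\to\cl O_2$ u.c.p. By Theorem \ref{KP}, it is a point-norm limit of maps $s^*\theta_j\Psi(\cdot)s$, with $s$ a nonunitary isometry. For such an $s$, choose an isometry $t\in\cl O_2$ with $tt^*=1-ss^*$. For self-adjoint $y\in\cl P$, the Schwarz inequality gives
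\[ \|t^*\theta_j\Psi(y)s\|^2\leq\bigl\|s^*\theta_j\Psi(y^2)s-(s^*\theta_j\Psi(y)s)^2\bigr\|. \]
The right side can be made arbitrarily small, because $\kappa_j$ is multiplicative. Now conjugate $\theta_j$ by the unitary $S_1s^*+S_2t^*$. After this change, $\theta_j\Psi|_{\cl P}$ is as close as we wish to a map
\begin{equation}\label{split} y\mapsto S_1\kappa_j(y_j)S_1^*+S_2\gamma_j(y)S_2^*, \end{equation}
where $\gamma_j$ is u.c.p. By Lemma \ref{polynomial}, we may take $\gamma_j$ with range in $\cl L$.

For $j>r$, approximate $\theta_j\Psi|_{\cl P}$ by a u.c.p.\ map with range in $\cl L$. Together with the maps \eqref{split}, this gives a u.c.p.\ map $\iota_0:\cl P\to\cl O_2^{r'}$ with coordinates in $\cl L$ and $\|\iota_0-\theta\Psi|_{\cl P}\|<\epsilon/2$, where $\theta=(\theta_j)_j$. Since the $\kappa_j$ are corners of $\iota_0$, it is a complete order embedding.

For $x\in G$, choose $x'\in\cl L^{r'}$ with $\|x'-\theta(x)\|<\epsilon/2$. Apply Lemma \ref{root} to the span of the coordinates of the elements $x'$ and of $\iota_0(\cl P)$, and let $\rho$ act in each coordinate. Put
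\[ \cl P'=M_k(\cl S_n)^{r'},\qquad\cl C'=M_k(\cl O_n)^{r'},\qquad\iota=\rho\iota_0. \]
The $*$-homomorphism $\rho\theta:\cl A\to\cl C'$ satisfies \eqref{norming}. So Lemma \ref{return} and Theorem \ref{realize} give a complete order embedding $\Psi':\cl C'\to\cl A$ with $\|\Psi'\rho\theta(u)-u\|<3\sqrt\delta$ on $F$. By the choice of $F$ and $\delta$, we have $\|\Psi'\iota-\Psi|_{\cl P}\|<\epsilon$, and $\|\Psi'\rho(x')-x\|<\epsilon$ for $x\in G$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
For a separable unital $C^*$-algebra $\cl A$, the following are equivalent:
\begin{enumerate}
\item $\cl A$ is nuclear and antiliminal;
\item $\cl A$ is locally approximated by Cuntz systems;
\item $\cl A$ is the closure of an increasing sequence of operator subsystems, each completely order isomorphic to a Cuntz system.
\end{enumerate}
The equivalence remains true if we add ``prime'' in $(1)$ and replace Cuntz systems by Cuntz blocks in $(2)$ and $(3)$.
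\end{thm}
\begin{proof}
Clearly $(3)$ implies $(2)$, and $(2)$ implies $(1)$ by Propositions \ref{nuclear} and \ref{necessary}.

Assume $(1)$, and let $(x_m)$ be dense in $\cl A$. Start with $\cl P_0=\bb C$ and apply Proposition \ref{step} repeatedly. We obtain Cuntz systems $\cl P_m$, $m\geq1$, which are blocks if $\cl A$ is prime, and complete order embeddings $\Psi_m:\cl P_m\to\cl A$ and $\iota_m:\cl P_m\to\cl P_{m+1}$ such that
\[ \|\Psi_{m+1}\iota_m-\Psi_m\|<2^{-m},\qquad\operatorname{dist}(x_i,\Psi_{m+1}(\cl P_{m+1}))<2^{-m}\quad(i\leq m). \]
The norm limit $\Phi_m=\lim_l\Psi_l\iota_{l-1}\cdots\iota_m$ exists. It is unital and completely isometric, so it is a complete order embedding. Since $\Phi_m=\Phi_{m+1}\iota_m$, the subsystems $\Phi_m(\cl P_m)$ increase. Since $\|\Phi_m-\Psi_m\|\leq2^{1-m}$, their union is dense.
\end{proof}

A finite dimensional simple $C^*$-algebra is itself $C^*$-nuclear. Together with Proposition \ref{nuclear}, this gives the following.

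\begin{cor}\label{hyperfinite}
A simple separable unital $C^*$-algebra is nuclear if and only if it is the closure of an increasing sequence of finite dimensional $C^*$-nuclear operator subsystems.
\end{cor}

\begin{remark}
By Proposition \ref{necessary}, Cuntz systems cannot approximate an algebra with a nonzero type I ideal. We do not know whether every nuclear $C^*$-algebra with such an ideal can be approximated by other finite dimensional $C^*$-nuclear systems. The Toeplitz algebra of the unit sphere in $\bb C^2$ is a natural test case.
\end{remark}

\section{An Embedding of Degree One}

In Lemma \ref{root}, the number $n$ grows exponentially with the length of the words. A trace allows us to keep $n=2$.

\begin{thm}\label{degreeone}
Let $\cl A$ be a separable unital exact $C^*$-algebra with a faithful amenable trace $\tau$. Then there is a unital injective $*$-homomorphism $\theta:\cl A\to\cl Q_\omega\otimes\cl O_2$ such that
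\[ \theta(\cl A)\subseteq\cl Q_\omega\otimes\cl S_2. \]
\end{thm}

For the proof, consider the unitized cone $\cl B=\{f\in C([0,1],\cl A):f(1)\in\bb C1\}$. Define an injective endomorphism $\Delta$ of $\cl B$ by $(\Delta f)(t)=f(\min\{2t,1\})$. We identify $\cl Q$ and $\cl Q_\omega$ with subalgebras of $\cl Q_\omega\otimes\cl O_2$.

\begin{lemma}\label{selfsimilar}
There are a unital embedding $\rho:\cl B\to\cl Q$ and an isometry $v\in\cl Q_\omega\otimes\Span\{S_1,S_2\}$ such that
\begin{enumerate}[(a)]
\item $v\rho(f)=\rho(\Delta f)v$ for all $f\in\cl B$;
\item $vv^*\rho(f)=\rho(f)$ whenever $f$ vanishes on $[1/2,1]$;
\item $v^*\cl Q_\omega v\subseteq\cl Q_\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $\cl B$ is exact and homotopy equivalent to $\bb C$. So it satisfies the UCT, whether or not $\cl A$ does, and $K_0(\cl B)=\bb Z[1]$. The trace $\tilde\tau(f)=\int_0^1\tau(f(t))\,dt$ is faithful. It is amenable, because the amenable traces form a weak$^*$ closed convex set. By Theorem \ref{Sch}, there is a unital embedding $\rho:\cl B\to\cl Q$ inducing $\tilde\tau$.

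Consider the unital embeddings of $\cl B$ into $M_2(\cl Q)\cong\cl Q$ given by
\[ f\mapsto\rho(\Delta f)\oplus\rho(\Delta f)\qquad\text{and}\qquad f\mapsto\rho(f)\oplus f(1). \]
They agree on $K_0$, and both induce the faithful amenable trace $f\mapsto\frac12\tilde\tau(f)+\frac12f(1)$. By Theorem \ref{Sch}, some unitary $W\in M_2(\cl Q_\omega)$ conjugates the first to the second. Let $(w_1,w_2)$ and $(w_1',w_2')$ be the rows of $W$. Then $w_1w_1^*+w_2w_2^*=1$, and
\[ w_i\rho(\Delta f)=\rho(f)w_i,\qquad w_i'\rho(\Delta f)=f(1)w_i'. \]
If $f(1)=0$, then $W^*W=1$ gives $w_i^*w_j\rho(\Delta f)=\delta_{ij}\rho(\Delta f)$.

Put $v=w_1^*\otimes S_1+w_2^*\otimes S_2$. For $x\in\cl Q_\omega$ we have $v^*xv=w_1xw_1^*+w_2xw_2^*$. So $v$ is an isometry and (c) holds. Statement (a) follows from the first intertwining relation by taking adjoints. Finally, $vv^*=\sum_{i,j}w_i^*w_j\otimes S_iS_j^*$, and the functions vanishing on $[1/2,1]$ are exactly the $\Delta f$ with $f(1)=0$. This proves (b).
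\end{proof}

\begin{proof}[Proof of Theorem \ref{degreeone}]
Let $0<c<1$. We say that a projection $e\in\cl Q_\omega$ \emph{cuts at} $c$ if $e\rho(f)=\rho(f)$ for all $f\in\cl B$ vanishing on $[c,1]$, and $e\rho(f)=0$ for all $f\in\cl B$ vanishing on $[0,c]$.

Such projections exist. Indeed, let $h\in\cl Q$ be the image of the function $t\mapsto t1$, and let $h_m\to h$ be positive contractions with finite spectrum. The projection represented by $(1_{[0,c)}(h_m))_m$ has the two properties for scalar functions. It then has them in general, since an $f$ vanishing on a closed set is a limit of products $gf$ with $g$ scalar and vanishing on that set.

Suppose that $e$ cuts at $c<1/2$. Choose a scalar function $g$ equal to $1$ on $[0,c]$ and to $0$ on $[1/2,1]$. Then $e=\rho(g)e$, so $e\leq vv^*$ by (b). Hence $v^*ev$ is a projection, and it lies in $\cl Q_\omega$ by (c). By (a) we have $v^*ev\rho(f)=v^*e\rho(\Delta f)v$, which shows that $v^*ev$ cuts at $2c$.

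Start with a projection $e_{-4}$ cutting at $2^{-9}$, and define $e_{j+1}=v^*e_jv$ for $-4\leq j\leq2$. Then $e_j$ cuts at $2^{j-5}$, and $e_j\leq vv^*$. Fix a scalar function $g$ with $g=1$ on $[0,1/2]$ and $g(1)=0$, and write $\tilde a=\rho(g\otimes a)$ for $a\in\cl A$. We claim that for $a,b\in\cl A$,
\begin{gather}
e_3\tilde a\tilde b=e_3\widetilde{ab},\qquad e_3\tilde1=e_3,\qquad e_3v\tilde av^*=e_3\tilde a,\label{mult}\\
e_{j+1}\tilde ae_j=\tilde ae_j\qquad(-4\leq j\leq2).\label{tri}
\end{gather}
By (a) and (b), $v\tilde av^*=\rho(\Delta g\otimes a)$. So \eqref{mult} holds because $g^2-g$, $g-1$ and $\Delta g-g$ vanish on $[0,1/4]$. For \eqref{tri}, take a scalar function $g_j$ equal to $1$ on $[0,2^{j-5}]$ and to $0$ on $[2^{j-4},1]$. Then $\tilde ae_j=\rho(gg_j\otimes a)e_j$, and $e_{j+1}\rho(gg_j\otimes a)=\rho(gg_j\otimes a)$. Taking $a=1$, we also see that the $e_j$ increase.

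For $|j|\leq3$ put $p_j=e_j-e_{j-1}$, and write $p=p_0$. Define $t_j=(v^*)^jp$ if $j\geq0$ and $t_j=v^{-j}p$ if $j<0$. Since $v^*p_jv=p_{j+1}$ and $vp_{j+1}v^*=p_j$, we have
\[ t_jt_j^*=p_j,\qquad t_{j+1}=v^*t_j. \]
Set $a_m=p\tilde at_m$ for $|m|\leq3$. By \eqref{tri} and its adjoint,
\[ p\tilde a=\sum_{|j|\leq1}p\tilde a\,t_jt_j^*,\qquad\text{and}\qquad a_m=0\quad\text{for }|m|\geq2. \]
By \eqref{mult}, $t_{j+1}^*\tilde at_{l+1}=t_j^*\tilde at_l$. Hence $t_j^*\tilde at_l=a_{l-j}$ whenever $|j|\leq1$ and $|l|\leq2$. It follows that $(a_m)^*=(a^*)_{-m}$ for $|m|\leq1$, and that
\[ (ab)_m=p\tilde a\tilde bt_m=\sum_{|j|\leq1}p\tilde at_j\,t_j^*\tilde bt_m=\sum_{|j|\leq1}a_jb_{m-j},\qquad|m|\leq2. \]
Summing over $m$, we conclude that
\[ \theta(a)=a_{-1}+a_0+a_1=p\tilde avp+p\tilde ap+p\tilde av^*p \]
defines a $*$-homomorphism with $\theta(1)=p$. Its range lies in $p\cl Q_\omega p\otimes\cl S_2$.

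Let $a\geq0$ and $\theta(a)=0$. The coefficient of $1\in\cl S_2$ gives $p\tilde ap=0$. Take a nonzero scalar function $f\geq0$ supported in $(2^{-6},2^{-5})$. Then $p\rho(f)=\rho(f)$, so $\rho(f^2\otimes a)=0$ and $a=0$. Thus $\theta$ is injective, and in particular $p\neq0$. Finally, $p\cl Q_\omega p\cong\cl Q_\omega$, since $p$ lifts to a sequence of nonzero projections and every nonzero corner of $\cl Q$ is isomorphic to $\cl Q$.
\end{proof}

\section{The Number of Isometries}

We now combine Theorems \ref{realize} and \ref{degreeone}.

\begin{thm}\label{number}
Let $\cl A$ be a simple, separable, unital, infinite dimensional nuclear $C^*$-algebra.
\begin{enumerate}
\item $\cl A$ is locally approximated by the systems $M_k(\cl S_1)$, $k\geq1$, if and only if it is quasidiagonal.
\item $\cl A$ is locally approximated by the systems $M_k(\cl S_2)$, $k\geq1$, if and only if it is stably finite.
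\item If $\cl A$ is not stably finite, there is no $n_0$ such that $\cl A$ is locally approximated by the systems $M_k(\cl S_n)$ with $k\geq1$ and $n\leq n_0$.
\end{enumerate}
\end{thm}
\begin{proof}
Fix $n\in\{1,2\}$. Suppose that there are u.c.p.\ maps $\theta_m:\cl A\to M_{k_m}(\cl O_n)$ such that, along a free ultrafilter $\omega$,
\begin{equation}\label{models}
\|\theta_m(ab)-\theta_m(a)\theta_m(b)\|\to0,\qquad\operatorname{dist}(\theta_m(a),M_{k_m}(\cl S_n))\to0
\end{equation}
for all $a,b\in\cl A$. As $\cl A$ is simple, the induced $*$-homomorphism into the ultraproduct is completely isometric. So, for given $F$ and $\delta$, condition \eqref{norming} holds for $\omega$-almost all $m$. Lemma \ref{return} and Theorem \ref{realize} then give complete order embeddings $\Psi_m:M_{k_m}(\cl O_n)\to\cl A$ with $\|\Psi_m\theta_m(u)-u\|<3\sqrt\delta$ on $F$. Hence $\cl A$ is locally approximated by the systems $M_k(\cl S_n)$.

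If $\cl A$ is quasidiagonal, then \eqref{models} holds for $n=1$, with maps into $M_{k_m}\subseteq M_{k_m}(\cl S_1)$.

If $\cl A$ is stably finite, then it has a trace \cite{BH82,HAA14}, which is faithful and amenable. Compose the embedding of Theorem \ref{degreeone} with the natural map $\cl Q_\omega\otimes\cl O_2\to(\cl Q\otimes\cl O_2)_\omega$. By the Choi--Effros theorem, the result lifts to u.c.p.\ maps $\theta_m':\cl A\to\cl Q\otimes\cl O_2$. These are asymptotically multiplicative, and $\operatorname{dist}(\theta_m'(a),\cl Q\otimes\cl S_2)\to0$. Choose conditional expectations $E_m$ of $\cl Q$ onto matrix subalgebras $M_{k_m}$ so large that $\theta_m=(E_m\otimes\operatorname{id})\theta_m'$ satisfies $\|\theta_m(a)-\theta_m'(a)\|\to0$ for all $a$. Then \eqref{models} holds for $n=2$.

Conversely, let $\cl P\subseteq\cl A$ be a copy of $M_k(\cl S_1)$. Proposition \ref{envelope} and evaluation at a point of $\bb T$ give a unital $*$-homomorphism $C^*(\cl P)\to M_k$. It extends to a u.c.p.\ map on $\cl A$ whose multiplicative domain contains $\cl P$. If such subsystems approximate $\cl A$ locally, these maps are asymptotically multiplicative, and by simplicity they are asymptotically isometric. Thus $\cl A$ is quasidiagonal, and $(1)$ is proved.

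Finally, suppose that $\cl A$ is locally approximated by systems $M_k(\cl S_n)$ with $n\leq n_0$. We show that $\cl A$ is stably finite, which proves $(3)$ and the rest of $(2)$. Let $\varphi$ be the tensor product of the normalized trace on $M_k$ with the state $S_\mu S_\nu^*\mapsto\delta_{\mu\nu}n^{-|\mu|}$ on $\cl O_n$. For $y=a\otimes1+\sum b_i\otimes S_i+\sum c_i\otimes S_i^*$, we have
\begin{align*}
\varphi(y^*y)&=\|a\|_2^2+\sum\|b_i\|_2^2+\tfrac1n\sum\|c_i\|_2^2,\\
\varphi(yy^*)&=\|a\|_2^2+\tfrac1n\sum\|b_i\|_2^2+\sum\|c_i\|_2^2.
\end{align*}
So $\varphi(y^*y)\leq n_0\varphi(yy^*)$ on $M_k(\cl S_n)$. For each approximating subsystem $\cl P$, pull $\varphi$ back to $C^*(\cl P)$ by Proposition \ref{envelope}, and extend it to a state of $\cl A$. A weak$^*$ cluster point $\mu$ of these states satisfies
\[ \mu(x^*x)\leq n_0\,\mu(xx^*),\qquad x\in\cl A. \]
The left kernel of $\mu$ is therefore self-adjoint, hence an ideal, and so $\mu$ is faithful. The functional $\mu_l=\operatorname{Tr}\otimes\mu$ on $M_l(\cl A)$ is faithful and satisfies the same inequality. Let $s\in M_l(\cl A)$ be an isometry and put $f=1-ss^*$. The projections $s^jf(s^*)^j$, $j\geq0$, are mutually orthogonal, and $\mu_l(f)\leq n_0\,\mu_l(s^jf(s^*)^j)$ for each $j$. Hence $\mu_l(f)=0$, and $s$ is unitary.
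\end{proof}

\begin{remark}
For quasidiagonal $\cl A$, even matrix algebras suffice \cite{BK01}, and part $(1)$ is included for comparison. Blackadar and Kirchberg asked whether every stably finite nuclear $C^*$-algebra is quasidiagonal. For simple algebras, Theorem \ref{number} identifies this with the question of whether two isometries can always be reduced to one. This is so under the UCT \cite{TWW17}, and quasidiagonality is also taken up in the recent preprint \cite{LIN26}. We do not claim that any simple nuclear algebra needs exactly two isometries. Part $(2)$ uses no quasidiagonality theorem for $\cl A$, and Theorem \ref{degreeone} uses neither nuclearity nor simplicity.
\end{remark}

\end{document}
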